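\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ric}{Ric}
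\DeclareMathOperator{\tr}{tr}
\newtheorem{theointro}{Theorem}
\newtheorem{corintro}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{example}{Example}

\title[Resolution by plt blow-ups]{Resolution of log terminal singularities
by plt blow-ups and approximation of singular K\"ahler--Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that every projective variety with log terminal singularities is
resolved by a sequence of plt blow-ups. We use such resolutions to obtain
singular K\"ahler--Einstein metrics, and extremal metrics on spaces with
arbitrary quotient singularities, as limits of smooth extremal K\"ahler metrics.
\end{abstract}
\maketitle

\section{Introduction}
In this paper we use the normalized volume of Li \cite{Li} as a resolution
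invariant. This allows us to extend to log terminal (klt) singularities the
resolutions of type $\mathfrak I$, which Apostolov and Rollin \cite{AR} attach
to certain isolated cyclic quotient singularities. Like theirs, our resolutions
extract one divisor at a time, and all the intermediate spaces are klt.

We then carry canonical metrics through these resolutions. More precisely, we
show that a singular K\"ahler--Einstein metric on a projective klt variety is a
limit of extremal K\"ahler metrics on a fixed resolution, smoothly on the
regular locus and with uniform global bounds. This gives the approximation
property expected by Sz\'ekelyhidi \cite{Sz} (cf.\ \S\ref{s:KE}).

\subsection{Resolution by plt blow-ups}
The elementary steps are the following.

\begin{dfn}
A \emph{plt blow-up} is a projective bimeromorphic morphism $X'\to X$ of normal
complex spaces whose exceptional locus is a prime divisor $D$, such that $-D$ is
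$\mathbb Q$-Cartier and relatively ample, and the pair $(X',D)$ is purely log
terminal.
\end{dfn}

\begin{example}
The blow-up of a manifold along a connected submanifold of codimension at least
two is a plt blow-up. So is the map
$\CC P^m_{-a_0,a_1,\dots,a_m}\to\CC^m/\Gamma_{\bf a}$ from a non-compact
weighted projective space used in \cite{AR}. A resolution of type $\mathfrak I$
is therefore a sequence of plt blow-ups.
\end{example}

We call a complex space \emph{locally algebraic} if each of its germs is
biholomorphic to a germ of an algebraic variety. Projective varieties,
orbifolds and spaces with isolated singularities are of this kind. We can now
state our main result.

\begin{theointro}\label{thm:res}
Let $X$ be a connected, compact, locally algebraic complex space with klt
singularities. Then there is a sequence of plt blow-ups
\begin{equation}\label{tower}
\pi\colon Y=X_N\to X_{N-1}\to\cdots\to X_0=X
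\end{equation}
such that $Y$ is smooth and every $X_i$ is klt. The map $\pi$ is an isomorphism
over $X^{\reg}$, and the action of $\Aut_0(X)$ lifts to every $X_i$.
\end{theointro}

Every algebraic klt singularity admits one plt blow-up \cite{Xu14}. The problem
is to choose them so that the process stops. This is classical for surfaces and
for simplicial toric varieties, and J.~A.~Chen \cite{JC} resolved terminal
threefolds by divisorial extractions, using their classification. The general
algorithms, from Hironaka's to the weighted ones of \cite{ATW,McQ}, give no
control of discrepancies on the intermediate spaces.

\subsection{Approximation of singular canonical metrics}
Suppose now that $X$ carries a K\"ahler form $\om_X$, invariant under a maximal
compact torus $\TT$ of the reduced automorphism group. Let $M$ be the Mabuchi
energy relative to $\TT$. Throughout, \emph{coercive} means coercive modulo
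$\TT^\CC$ (see \S\ref{s:energy}). We fix a K\"ahler form $\om_Y$ on $Y$.

\begin{theointro}\label{thm:metric}
Let $\pi\colon Y\to X$ be as in Theorem~\ref{thm:res}, and assume that $M$ is
coercive on $(X,\om_X)$. Then $Y$ admits K\"ahler forms $\om_k\ge\pi^*\om_X$,
converging smoothly to $\pi^*\om_X$, and extremal K\"ahler metrics
$\hat\om_k=\om_k+dd^c\vp_k$ with the following properties.
\begin{enumerate}
\item There are $C>0$, $p>1$ and a continuous function $\gamma\ge0$, vanishing
only on the exceptional divisor, such that for all $k$
$$|\vp_k|\le C,\qquad \hat\om_k^n/\om_Y^n>\gamma,\qquad
\|\hat\om_k^n/\om_Y^n\|_{L^p(\om_Y^n)}\le C.$$
\item The $\hat\om_k$ converge in $C^\infty_{\rm loc}(X^{\reg})$ to an extremal
metric whose potential is bounded and minimizes $M$.
\end{enumerate}
If $\TT$ is trivial, the $\hat\om_k$ have constant scalar curvature.
\end{theointro}

Results of this kind were proved by Sz\'ekelyhidi \cite{Sz} when $-K_Y$ is
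relatively nef, and by Boucksom--Jonsson--Trusiani \cite{BJT} and Pan--T\^o
\cite{PT} when $X$ has a resolution of Fano type. Whether such a resolution
always exists is asked in \cite{BJT}. Theorem~\ref{thm:res} makes this
hypothesis unnecessary. Two recent works are related. Liu \cite{YL} constructs
singular constant scalar curvature (cscK) metrics on polarized klt varieties
from coercivity, by means of twisted equations whose solutions are not cscK.
Sj\"ostr\"om Dyrefelt \cite{SD} finds cscK metrics on a birational model of any
projective variety, in classes which collapse onto a curve.

\subsection{Remarks and Applications}

\subsubsection{Singular K\"ahler--Einstein metrics}\label{s:KE}
Properties (1) and (2) are those by which \cite{Sz} defines approximation by
cscK metrics.

\begin{corintro}\label{cor:KE}
Let $\om_{KE}$ be a singular K\"ahler--Einstein metric, with Einstein constant
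$\lambda$, on a projective klt variety $X$. Then the conclusion of
Theorem~\ref{thm:metric} holds with limit $\om_{KE}$. If $\lambda\le0$ or
$\Aut(X)$ is discrete, then $(X,\om_{KE})$ can be approximated by cscK metrics.
\end{corintro}

\subsubsection{Extremal orbifolds}
The gluing theory of \cite{AP,ALM} resolves extremal orbifolds with isolated
singularities, given scalar-flat ALE models such as those of \cite{AR}.
Najafpour \cite{Na} treats certain cyclic singularities of depth one. The next
result places no condition on the isotropy groups or on the singular strata.

\begin{corintro}\label{cor:orb}
Let $X$ be a compact complex space with quotient singularities, and $\om$ an
extremal K\"ahler orbifold metric on $X$. Then the conclusion of
Theorem~\ref{thm:metric} holds with limit $\om$. In particular, $X$ has a
resolution which carries extremal K\"ahler metrics.
\end{corintro}

\subsubsection{Sources and limits of the method}
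The proof of Theorem~\ref{thm:res} replaces the multiplicity by the volume
density, and maximal contact by the directions in which the K-semistable cone
has weight one. A differential-geometric precedent is the use of densities in
Sun's study of bubbling \cite{Sun}. The secondary invariant is that of
\cite{ATW,McQ}, with real weights, and we blow up in the cobordant form of
W{\l}odarczyk \cite{Wl}. We rely on the stable degeneration theorem and on its
family version, due to Z.~Chen \cite{ZC}. These results are algebraic, which is
why we assume local algebraicity. We do not answer the question of \cite{BJT}
itself, and we do not prove Gromov--Hausdorff convergence in
Theorem~\ref{thm:metric}.

\section{Weighted blow-ups of torus quotients}\label{s:torus}
In this section we set up the blow-ups, and treat abelian quotient
singularities as a first case. Let $X$ be as in Theorem~\ref{thm:res}, of
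dimension $n$.

\begin{dfn}
A \emph{model} is a connected, locally algebraic klt space $W$ with a proper
action of a torus $H=(\CC^*)^r$, a commuting action of $\Aut_0(X)$, and an
equivariant proper morphism $W/H\to X$ which is an isomorphism over $X^{\reg}$.
We require that $H$ act freely over $X^{\reg}$, and that every prime divisor of
$W$ lying over $X^{\sing}$ be Cartier.
\end{dfn}

The space $X$ is a model, with $r=0$. By the slice theorem, a model $W$ is
locally $S\times\CC^r$ and $W/H$ is locally $S/\Gamma$, where $S$ is a locally
algebraic klt space of dimension $n$ and $\Gamma$ is finite. The ramification
divisor of $S\to S/\Gamma$ is Cartier. Hence $W/H$ is $\mathbb Q$-Gorenstein,
and therefore klt.

A \emph{weighted centre} consists of a connected submanifold $Z\subset W$ lying
over $X^{\sing}$, and of $H\times\Aut_0(X)$-invariant ideals $\cI_m$,
$m\in\ZZ$, trivial off $Z$, with the following form near $Z$. For some local
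embedding of $W$ with coordinates $x_i$, and some integer weights $a_i\ge0$, we
have $Z=\{x_i=0:a_i>0\}$, and $\cI_m$ is generated by the monomials of weight at
least $m$. We put
\begin{equation}\label{rees}
B=\Spec_W\bigoplus_{m\in\ZZ}\cI_m s^{-m}.
\end{equation}
This space has local coordinates $s$ and $x_i'=s^{-a_i}x_i$, on which $\CC^*$
acts with weights $-1$ and $a_i$, and $B\setminus\{s=0\}=W\times\CC^*$. Let
$B^+$ be the complement in $B$ of $\{x'_i=0:a_i>0\}$.

\begin{lemma}\label{l:blowup}
Suppose that $B$ is locally algebraic, and that $B$ and its divisor $\{s=0\}$
are klt. Then $B^+$ is a model for $H'=H\times\CC^*$, and $B^+/H'\to W/H$ is a
plt blow-up or an isomorphism.
\end{lemma}
\begin{proof}
The quotient $B^+/\CC^*$ is $\operatorname{Proj}_W\bigoplus_{m\ge0}\cI_m$.
Hence $H'$ acts properly, and $X'=B^+/H'$ is projective over $W/H$. The divisor
$\{s=0\}$ is normal and connected, so its image $D\subset X'$ is prime, and $-D$
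is relatively ample. Any other prime divisor of $B^+$ over $X^{\sing}$ is the
pull-back of a Cartier divisor of $W$ minus a multiple of $\{s=0\}$. Thus $B^+$
is a model.

By inversion of adjunction, $(B^+,\{s=0\})$ is plt. Passing to finite quotients
of slices, and discarding the remaining $\mathbb Q$-Cartier branch divisors, we
see that $(X',D)$ is plt. If $D$ is not exceptional, the map is an isomorphism.
\end{proof}

The next statement is a simple case of destackification, compare \cite{Be}. Its
building blocks are the spaces $\CC P^m_{-a_0,a_1,\dots,a_m}$ of \cite{AR},
taken in families and modulo finite groups.

\begin{prop}\label{p:abelian}
If $W$ is a smooth model, then finitely many plt blow-ups lead from $W/H$ to the
quotient of a smooth model on which the torus acts freely.
\end{prop}
\begin{proof}
Let $g>1$ be the largest order of a stabilizer. The locus $W_g$ where it is
attained is closed and has finitely many components, and the stabilizer is
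constant on each. Choose a component, an element $h\neq1$ of its stabilizer, of
order $a_0$, and the component $Z$ of the fixed set of $h$ which contains it.
Put $\xi=e^{2\pi i/a_0}$. Near $Z$ there are coordinates with
$h^*x_i=\xi^{a_i}x_i$ and $0\le a_i<a_0$. Every monomial in an eigenfunction of
eigenvalue $\xi^{a_i}$ has weight congruent to $a_i$ modulo $a_0$, hence at
least $a_i$. So these weights define a weighted centre, independent of the
coordinates.

The space $B$ is smooth, and Lemma~\ref{l:blowup} applies. The element
$(h,\xi^{-1})\in H'$ acts by $(s,x')\mapsto(\xi s,x')$. It generates a group
$\Lambda$ of order $a_0$, acting freely where $s\ne0$. Hence $B^+/\Lambda$ is a
smooth model for $H'/\Lambda$, with the same quotient as $B^+$. Where $s\neq0$,
the stabilizers are those of $W\setminus Z$. Where $s=0$, some $x_i'$ with
$a_i>0$ is non-zero, so the stabilizer in $H'/\Lambda$ has order at most
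$ga_i/a_0<g$. Each component of $W_g$ is contained in $Z$ or disjoint from it.
We have thus removed at least one component, and we conclude by induction.
\end{proof}

\section{The general case: Proof of Theorem~\ref{thm:res}}
It remains to reach a smooth model, which we do in three steps. In
\S\ref{s:density} we write a klt germ as a deformation of a germ of the same
volume density, whose cone has no derivations of negative weight. In
\S\ref{s:normal} we put this deformation in normal form. In \S\ref{s:inv} we
show that the normal form determines an invariant and a centre, and that the
invariant improves when the centre is blown up.

Until \S\ref{s:end}, $(X,x)$ denotes an algebraic germ of dimension $n$, taken
up to \'etale equivalence. Functions are algebraic power series unless they are
called formal. The implicit function theorem holds in this class.

\subsection{The volume density}\label{s:density}
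For a valuation $v$ centred at a klt point $x$, let $A(v)$ be the log
discrepancy, $\fa_\lambda(v)=\{v\ge\lambda\}$, and
$\vol(v)=\lim n!\,\lambda^{-n}\dim\cO_{X,x}/\fa_\lambda(v)$. The \emph{density}
is
$$\Theta(X,x)=\inf_v\,(A(v)/n)^n\vol(v)>0.$$
We use the following known results.
\begin{itemize}
\item[(V1)] The infimum is attained by a unique valuation $v_x$ with
$A(v_x)=n$, called the \emph{minimizer}. Moreover $\Spec\gr_{v_x}\cO_{X,x}$ is
a klt variety of dimension $n$ \cite{Bl,Xu20,LX,XZ1,XZ2}. Since $A$ and $\vol$
are unchanged by completion, $\Theta$ and $v_x$ depend only on
$\hat\cO_{X,x}$.
\item[(V2)] Let $(X,x)$ be normal and $\mathbb Q$-Gorenstein, and let $v$ be a
valuation centred at $x$ such that $C=\Spec\gr_v\cO_{X,x}$ is a klt variety of
dimension $n$. Let $\wt$ be the valuation on $C$ given by the grading. Then
$(X,x)$ is klt, $v$ and $\wt$ have the same volume and log discrepancy, and one
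is the minimizer if and only if the other is \cite{LX}. Here $mA(\wt)$ is the
weight of a homogeneous generator of $mK_C$.
\item[(V3)] We have $\Theta\le1$, with equality exactly at smooth points
\cite{LiuXu}. In each dimension, $\Theta$ takes only finitely many values above
any positive number \cite{XZ3}.
\item[(V4)] We have $\Theta(X\times\CC,(x,0))=\Theta(X,x)$ \cite{LZ}. Hence the
minimizer of $X\times\CC$ is obtained from $v_x$ by giving weight $1$ to the new
coordinate.
\item[(V5)] In a flat $\mathbb Q$-Gorenstein family of klt germs over a normal
base, $\Theta$ is Zariski lower semicontinuous \cite{BL}. Suppose that the base
is a smooth curve and that $\Theta$ is constant. Then the total space has a
multiplicative filtration by ideals $\fa_\lambda$, with $\cO/\fa_\lambda$ finite
and flat over the base, which restricts on every fibre to the filtration of the
minimizer \cite{ZC}.
\end{itemize}

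The inequality in the next lemma is the Lichnerowicz bound of \cite{GMSY}. The
last part of the proof follows an argument of \cite{LWX}.

\begin{lemma}\label{l:slice}
Let $(X,x)$ be a singular klt germ, and let $f$ vanish at $x$. Then
$v_x(f)\ge1$. If $v_x(f)=1$, then $\{f=0\}$ is klt of density $\Theta(X,x)$, and
its minimizer is the quotient filtration of $v_x$.
\end{lemma}
\begin{proof}
The graded ring of the quotient filtration is the quotient of the domain
$R=\gr_{v_x}\cO_{X,x}$ by the initial form of $f$. By (V1) and (V2) we may
therefore assume that $X=\Spec R$, that $v_x=\wt$, and that $f$ is homogeneous,
of weight $\lambda$. The grading defines the action of a torus. If $u\ge0$ is an
invariant valuation on $R$ and $t\ge0$, there is an invariant valuation equal to
$\wt+tu$ on homogeneous elements. Its log discrepancy is $n+tA(u)$, see
\cite{LX}.

Let $E_0$ be a component of $\{f=0\}$, with ideal $\fp$, and let $E$ be an
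invariant prime divisor over $X$. Choose a homogeneous $g\notin\fp$ of weight
$\lambda'>0$, with $\ord_Eg>0$ if $E\ne E_0$. The ring $R$ has a basis formed by
the $f^ih$ and the $f^ig^jh'$, where $h$ and $h'$ lift homogeneous bases of
$\fp/(f)$ and $R/(\fp,g)$. Counting the basis elements of bounded value gives
$$\frac{\vol(\wt+t\ord_E)}{\vol(\wt)}\le\frac{\lambda}{\lambda+t\ord_Ef}
\Big(1-c+\frac{c\lambda'}{\lambda'+t\ord_Eg}\Big),$$
where $c\in(0,1]$ is the ratio of the volumes of the graded rings $R/\fp$ and
$R/(f)$. The left-hand side is at least $(1+tA(E)/n)^{-n}$. Differentiating at
$t=0$, we get
$$A(E)\ge\ord_E(f)/\lambda+c\ord_E(g)/\lambda'.$$
For $E=E_0$ this gives $\lambda\ge1$. If $\lambda=1$, it gives
$\ord_{E_0}f=1$, and $A(E)>\ord_Ef$ for all $E\neq E_0$. Using an equivariant
log resolution, we see that $\operatorname{div}f=E_0$ and that $(X,E_0)$ is plt.
By adjunction $E_0$ is klt, and on $E_0$ the valuation $\wt$ has log discrepancy
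$n-1$ and volume $\Theta(X,x)$.

Let $u$ be the minimizer of $E_0$. It is invariant, by uniqueness. For
$0<t\le1$, the valuation $u_t=(1-t)\wt+tu$ has log discrepancy $n-1$ and graded
ring $R'=\gr_u(R/f)$. Its volume $V(t)$ is a smooth convex function on $[0,1]$.
Choose homogeneous $z_i\in R$ whose classes generate $R'$, and lift finitely
many defining relations of $R'$ to homogeneous relations between the $z_i$ and
$f$. Give $z_i$ the weight $u_t(z_i)$, and $f$ the weight $1+Lt$. If $L$ is
large, independently of $t$, the terms containing $f$ are not initial. The
graded ring of the resulting filtration of $R$ is then a quotient of the domain
$R'[f]$, and equals it for dimension reasons. By (V2) we obtain a valuation with
log discrepancy $n+Lt$ and volume $V(t)/(1+Lt)$. Thus
$$(1+Lt/n)^nV(t)\ge(1+Lt)V(0).$$
It follows that $V'(0)\ge0$, and $V(1)\ge V(0)$ by convexity. Hence $\wt$ is the
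minimizer of $E_0$.
\end{proof}

We call a singular klt germ a \emph{core} if its minimizer is $>1$ on the
maximal ideal.

\begin{lemma}\label{l:core}
Let $(X,x)$ be a singular klt germ, let $w\colon(X,x)\to(\CC^k,0)$ be a map, and
put $X_0=w^{-1}(0)$.
\begin{itemize}
\item[(a)] Suppose that the $w_i$ give a basis of the weight one part of
$\gr_{v_x}\cO_{X,x}$. Then they form a regular sequence in this ring, $w$ is
flat, and $X_0$ is a core of density $\Theta(X,x)$ whose minimizer is the
quotient filtration of $v_x$.
\item[(b)] If $w$ is flat and $X_0$ is klt, then $\Theta(X,x)\ge\Theta(X_0,x)$.
If equality holds and $X_0$ is a core, then $w$ is as in {\rm(a)}.
\item[(c)] The graded ring of the minimizer of a core has no non-zero
derivation of negative weight.
\end{itemize}
\end{lemma}
\begin{proof}
For (a), apply Lemma~\ref{l:slice} $k$ times.

For (b), consider the family
$\{w=tw'\}\subset X\times\CC^k_{w'}\times\CC_t$ over $\CC_t$. Its fibre is $X$
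for $t\ne0$, and $X_0\times\CC^k$ for $t=0$. The inequality follows from (V4)
and (V5). In the equality case, take $\lambda$ slightly larger than $1$. The
functions $1,w'_1,\dots,w'_k$ form a basis of the vector bundle
$\cO/\fa_\lambda$ at $t=0$, and hence at some $t\ne0$.

For (c), let $\eta$ be a homogeneous derivation of negative weight. If $\eta$
did not vanish at the vertex, the cone would be analytically a product with
$\CC$ there. By (V4) it would then have a function of weight $1$, which is
excluded. As $\eta$ is locally nilpotent, $\exp\eta$ is thus an automorphism
fixing the vertex. It preserves $\wt$ by (V1) and (V2), and this forces
$\eta=0$.
\end{proof}

\subsection{Normal forms}\label{s:normal}
Let $(X,x)$ be a singular klt germ, embedded at the origin of
$\CC^k_w\times\CC^m_z$, with ideal generated by functions
$F_j=\sum_\alpha c_{j\alpha}(w)z^\alpha$. Fix real numbers $d_i>1$ and $e_j>0$,
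and put $|\alpha|=\sum d_i\alpha_i$. We write
$$f_j=\sum_{|\alpha|=e_j}c_{j\alpha}(0)z^\alpha,\qquad
F^-(w)=\Big(\sum_{|\alpha|<e_j}c_{j\alpha}(w)z^\alpha\Big)_j\in
P:=\bigoplus_j\CC[z]_{<e_j}.$$
The finite-dimensional space $P$ is graded by $|\alpha|-e_j$.

\begin{dfn}
These data form a \emph{presentation} if the following hold.
\begin{itemize}
\item[(P1)] The map $w$ is flat on $X$, and its fibre $X_0$ is klt of density
$\Theta(X,x)$. We denote by $v_0$ the minimizer of $X_0$, and by $G$ its graded
ring.
\item[(P2)] We have $F^-(0)=0$ and $v_0(z_i)\ge d_i$, and the induced graded map
$\CC[z]/(f_j)\to G$ is an isomorphism.
\item[(P3)] The map $F^-$ takes values in a graded subspace $K\subset P$ for
which the following map is injective:
$$\bigoplus_iG_{<d_i}\oplus K\to\bigoplus_jG_{<e_j},\qquad
(\eta,\kappa)\mapsto\Big(\sum_i\eta_i\frac{\partial f_j}{\partial z_i}
+\kappa_j\Big)_j.$$
\end{itemize}
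\end{dfn}

Condition (P3) plays the role of Hironaka's preparation of coordinates. By a
\emph{weighting} of a power series ring we mean a monomial valuation $\mu$ in
some formal coordinates, with weights $b_1\ge\dots\ge b_k\ge0$. A weighting of
$\CC[[w]]$ is \emph{admissible} if $\mu(c_{j\alpha})\ge e_j-|\alpha|$ for all
$j,\alpha$. We use the same term for weightings at nearby points of $\CC^k$.

\begin{dfn}
A \emph{normal form} is a presentation, together with weights $b$ which are
admissible in the coordinates $w$ and satisfy the following condition.
\begin{itemize}
\item[(T)] For each $i$ with $b_i>0$ there are $c=c_{j\alpha}$ and
$\gamma=(\gamma_1,\dots,\gamma_i,0,\dots,0)$, with $\gamma_i\ge1$ and
$b\cdot\gamma=e_j-|\alpha|$, such that $\partial^\gamma c(0)\ne0$ and
$\partial_1^{\gamma_1}\cdots\partial_i^{\gamma_i-1}c$ vanishes on
$\{w_1=\dots=w_i=0\}$.
\end{itemize}
\end{dfn}

\begin{example}
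For $z_1^2+z_2^2+z_3^2+w^l=0$ with $l\ge4$, the core is $\CC^2/\pm1$. Here
$\Theta=1/2$, $d=(2,2,2)$, $e=4$ and $b=4/l$.
\end{example}

\begin{lemma}\label{l:exist}
Every singular klt germ has a presentation. Every presentation becomes a normal
form after a change of the coordinates $w$.
\end{lemma}
\begin{proof}
Take $w$ as in Lemma~\ref{l:core}(a). Lift homogeneous generators of $G$ to
functions $z_i$, and defining relations $f_j$ of $G$ to equations $F_j$ of $X$.
The $F_j(0,z)$ generate the ideal of $X_0$, so the $F_j$ generate the ideal of
$X$ by flatness. This gives (P1) and (P2).

For $\eta_i\in\CC[z]_{<d_i}$ and $h_{jl}\in\CC[z]_{<e_j-e_l}$, put
$\tilde F_j=(F_j+\sum_l h_{jl}F_l)(w,z+\eta(z))$. At the origin, the derivative
of $\tilde F^-$ in $(\eta,h)$ is the graded map
$$L(\eta,h)=\Big(\sum_i\eta_i\partial_if_j+\sum_lh_{jl}f_l\Big)_j$$
plus terms which raise the degree. Let $K$ be a graded complement to the image
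of $L$. Then the derivative is onto $P/K$. By the implicit function theorem,
there are $\eta(w)$ and $h(w)$, vanishing at $0$, for which $\tilde F^-$ takes
values in $K$. If $(\eta,\kappa)$ is in the kernel of the map in (P3), then
$\kappa$ lies in the image of $L$. So $\kappa=0$, and $\eta=0$ by
Lemma~\ref{l:core}(c). Thus $\tilde F$ is a presentation.

We arrange (T) by induction on $i$. Suppose that $w_p$ and $b_p$ have been found
for $p<i$, and let $y_i,\dots,y_k$ be the remaining coordinates. Let $b_i\ge0$
be the least number for which $(b_1,\dots,b_{i-1},b_i,\dots,b_i)$ is admissible.
It exists for $i=1$ because $F^-(0)=0$, and it is at most $b_{i-1}$ for $i>1$.
If $b_i=0$ we stop. Otherwise, in some $c_{j\alpha}$, the coefficient $g(y)$ of
some $w_1^{\gamma_1}\cdots w_{i-1}^{\gamma_{i-1}}$ has order $\gamma_i\ge1$,
with $b\cdot\gamma=e_j-|\alpha|$. After a linear change of $y$ we have
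$\partial_{y_i}^{\gamma_i}g(0)\ne0$. Then
$\{\partial_{y_i}^{\gamma_i-1}g=0\}$ is a graph $y_i=h(y_{i+1},\dots,y_k)$, and
we put $w_i=y_i-h$. These changes preserve the earlier conditions.
\end{proof}

Weights are ordered lexicographically. The next lemma is the maximal contact
argument of \cite{ATW}, for real weights.

\begin{lemma}\label{l:optimal}
Given a normal form, let $\mu$ be an admissible weighting at a point $q\in\CC^k$
near $0$, with weights $b'$. Then $b'\ge b$. If $b'=b$, then $w_i(q)=0$ whenever
$b_i>0$, and $\mu$ is the weighting by $b$ in the coordinates $w-w(q)$.
\end{lemma}
\begin{proof}
Assume $b'\le b$. Suppose inductively that $b'_p=b_p$ and $w_p(q)=0$ for $p<i$,
and that $\mu$ is monomial in coordinates $w_1,\dots,w_{i-1},y_i,\dots,y_k$,
where the $y_p$ depend only on $w_i,\dots,w_k$. Then $b_i'\le b_i$, and we are
done if $b_i=0$.

Otherwise take $c$ and $\gamma$ from (T), and let $g$ be the coefficient of
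$w_1^{\gamma_1}\cdots w_{i-1}^{\gamma_{i-1}}$ in $c$. Admissibility gives
$\mu(g)\ge\gamma_ib_i$. Each derivation of $\CC[[y]]$ lowers $\mu$ by at most
$b_i'$. Since $\partial_i^{\gamma_i}g$ is a unit, $b_i'=b_i$. Since
$\partial_i^{\gamma_i-1}g$ is a unit times $w_i$, we get $\mu(w_i)\ge b_i$.
Hence $w_i(q)=0$, and $w_i$ can replace one of the $y_p$ of weight $b_i$.
Restricting the other $y_p$ to $\{w_i=0\}$ changes them by multiples of $w_i$,
and does not change $\mu$. This completes the induction.
\end{proof}

We next show that the coordinates $z$ of a presentation are as good as any
others. Let $A=\CC[[u_1,\dots,u_p]]$ be a local $\CC[[w]]$-algebra, with a
weighting $\mu$ which is monomial in $u$, and put $R=A[[z]]/(F_j)$. Consider
elements $\zeta_i\in R$ with weights $d'_i>0$, such that
$v_0(\zeta_i|_{X_0})\ge d_i'$ and such that their classes generate $G$. We write
$|\alpha|$ also for the weight of $\zeta^\alpha$. Choose monomials
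$\zeta^\alpha$, $\alpha\in\cS$, which give a basis of $G$. By flatness, every
element of $R$ has a unique expansion $\sum_{\cS}a_\alpha\zeta^\alpha$ with
$a_\alpha\in A$. For $0<t\le1$ we set
$$\mu_t\Big(\sum_{\cS}a_\alpha\zeta^\alpha\Big)
=\min_\alpha\big(\mu(a_\alpha)+t|\alpha|\big).$$
We say that $\zeta$ is \emph{$\mu$-compatible} if
$\mu_1(\zeta^\gamma)\ge|\gamma|$ for every monomial $\zeta^\gamma$.

Here is a sufficient condition. Suppose that $\zeta$ satisfies relations
$F_j'(u,\zeta)=0$ whose monomials have weight at least $e'_j$, and that the
parts $f_j'$ of weight $e_j'$ of $F'_j(0,\zeta)$ generate the relations of $G$.
Then expansions are computed by repeatedly replacing $f_j'$ with $f_j'-F_j'$.
This \emph{division} converges, since each step raises the order in $u$ or the
weight in $\zeta$. It never lowers the total weight, so $\zeta$ is
$\mu$-compatible.

\begin{lemma}\label{l:rigid}
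If $\zeta$ is $\mu$-compatible, then $\mu_1(z_i)\ge d_i$ and
$\mu(c_{j\alpha})\ge e_j-|\alpha|$ for all $i,j,\alpha$.
\end{lemma}
\begin{proof}
Compatibility persists when the weights of $\mu$ increase. By passing to a
limit, we may therefore assume that they are positive. Let $t\le1$ be maximal
such that
$$\mu_t(z_i)\ge td_i,\qquad\mu(c_{j\alpha})\ge t(e_j-|\alpha|).$$
These conditions involve finitely many elements of $A$, all in the maximal ideal
by (P2). Thus $t>0$.

Suppose that $t<1$. In the expansion of $\zeta^\gamma$ we have
$\mu(a_\alpha)\ge\max(0,|\gamma|-|\alpha|)$. Hence
$\mu(a_\alpha)+t|\alpha|\ge t|\gamma|$, with equality only if
$|\alpha|=|\gamma|$ and $a_\alpha(0)\ne0$. So $\mu_t$ is a multiplicative
filtration, with graded ring $G[u]$. The class of $z_i$ in degree $td_i$ has the
form $\bar z_i=z_i+\sum_{\beta\ne0}u^\beta\eta_{\beta i}$, with
$\eta_{\beta i}\in G_{<d_i}$. In degree $te_j$, the equation $F_j=0$ reads
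$$f_j(\bar z)+\sum_{\beta\ne0}u^\beta\kappa_{\beta j}(\bar z)=0.$$
Here $\kappa_\beta$ is a homogeneous component of the coefficient of $u^\beta$
in $F^-$, so $\kappa_\beta\in K$. As $t$ is maximal, some
$(\eta_\beta,\kappa_\beta)$ is non-zero. For such a $\beta$ of least total
degree, the coefficient of $u^\beta$ gives
$\sum_i\eta_{\beta i}\partial_if_j+\kappa_{\beta j}=0$ in $G$. This contradicts
(P3).
\end{proof}

We apply this first to the minimizer. By Lemma~\ref{l:core}, we can choose
$\zeta$ with $v_x(\zeta_i)\ge d_i'$, and then the $w^\beta\zeta^\alpha$,
$\alpha\in\cS$, give a basis of $\gr_{v_x}\cO_{X,x}$. Thus $v_x=\mu_1$ for the
weights $(1,\dots,1)$, and $\zeta$ is compatible. Lemmas~\ref{l:rigid} and
\ref{l:optimal} now show that, in any normal form,
\begin{equation}\label{one}
\text{the weights $(1,\dots,1;d)$ on $(w;z)$ define $v_x$,}\qquad b_1\le1.
\end{equation}

\subsection{The invariant and its centre}\label{s:inv}
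Given a normal form, let $\cF^\lambda\subset\cO_{X,x}$ be the ideal generated by
the monomials in $(w,z)$ of $(b,d)$-weight at least $\lambda$.

\begin{prop}\label{p:unique}
The weights $b$ and the completed ideals $\cF^\lambda$ depend only on
$\hat\cO_{X,x}$.
\end{prop}
\begin{proof}
Let $(w',z',F',b')$ be a second normal form. By Lemma~\ref{l:core}(b) and
\eqref{one}, both $w$ and $w'$ are coordinates on the formal subspace
$\{z'=0\}$ of the second ambient space. So there are formal coordinates $u$ of
$A=\CC[[w]]$ with $u\equiv w'$ modulo $(z')$. Since $d_i'>1\ge b'_p$, replacing
$w'$ by $u$ changes neither $\cF'$, nor the lower bounds $e_j'$ for the weights
in $F'_j$, nor the $f'_j$. By \eqref{one} and Lemma~\ref{l:core}(a), the $z'_i$
generate $G$, with relations $f_j'$.

Let $\mu$ be the weighting of $A$ by $b'$ in the coordinates $u$. By division,
$z'$ is $\mu$-compatible. Lemma~\ref{l:rigid} shows that $z_i\in(\cF')^{d_i}$,
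and that $\mu$ is admissible for the first normal form. By
Lemma~\ref{l:optimal}, $b'\ge b$, and by symmetry $b'=b$. The same lemma then
gives $\mu(w_i)=b_i$. Hence $\cF^\lambda\subset(\cF')^\lambda$, and equality
follows by symmetry.
\end{proof}

We can therefore define
$$\inv(X,x)=(\Theta(X,x),b_1,\dots,b_k,0,0,\dots),$$
with the value $(1,0,\dots)$ at smooth points. Larger values, in the
lexicographic order, correspond to milder singularities. By (V4), $\inv$ is
unchanged on taking a product with $\CC$.

To blow up we need integer weights. Let $\Sigma$ be a finite set of non-negative
reals containing $0$ and all $b_i,d_i,e_j$. Choose a homomorphism $\phi$ from
the group generated by $\Sigma$ to $\ZZ$ such that
\begin{equation}\label{phi}
\phi(\lambda)>\phi(\sigma)\quad\text{if $\sigma\in\Sigma$ and $\lambda>\sigma$
is a sum of elements of $\Sigma$.}
\end{equation}
To find one, approximate the inclusion in $\mathbb R$ by a rational homomorphism
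and clear denominators.

\begin{lemma}\label{l:rees}
Given a presentation and weights $b$ which are admissible in the coordinates
$w$, let $B$ be the space \eqref{rees} for the weights $(\phi(b),\phi(d))$.
Then $B$ and $\{s=0\}$ are klt near the origin. The coordinates $(w',s;z')$ and
the functions $F'_j=s^{-\phi(e_j)}F_j$ form a presentation of $(B,0)$, with the
same $\Theta$, $d$, $e$ and $f_j$. If the given data are a normal form, so are
the new ones, with weights $(b,0)$.
\end{lemma}
\begin{proof}
By \eqref{phi}, we obtain $F'_j$ from $F_j(w',z')$ by multiplying each monomial
of weight $>e_j$ by a positive power of $s$. So $F_j'(0,0,z')=f_j(z')$, and
admissibility and (T) are inherited. So is (P3), because $K$ is graded.

Division by the $F_j$ does not lower the integer weights either. Hence the
completion of $\cI_m$ consists of the expansions
$\sum_\cS a_\alpha(w)z^\alpha$ of integer weight at least $m$. It follows that
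the $(z')^\alpha$, $\alpha\in\cS$, form a topological basis of
$\hat\cO_{B,0}/(s)$ over $\CC[[w']]$. Thus $(w',s)$ is flat, with fibre
$\Spec G$, and the $F_j'$ generate the ideal of $B$. In particular, $B$ and
$\{s=0\}$ are normal at $0$.

A local generator of a multiple of $K_X$ gives a pluricanonical form on $B$
whose divisor is a multiple of the prime divisor $\{s=0\}$. So $B$ is
$\mathbb Q$-Gorenstein, and both spaces are klt by inversion of adjunction.
Lemma~\ref{l:core}(b) gives $\Theta(B,0)\ge\Theta(X,x)$. The reverse inequality
follows from semicontinuity along the line $w'=z'=0$, since $B=X\times\CC^*$
where $s\neq0$.
\end{proof}

\begin{prop}\label{p:open}
Given a normal form at $x$, put $Z=\{z=0,\ w_i=0\text{ if }b_i>0\}$. Near $x$
we have $\inv\ge\inv(X,x)$, with equality exactly on $Z$. The given data,
recentred, are a presentation at every nearby point of density $\Theta(X,x)$,
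and a normal form at every nearby point of $Z$.
\end{prop}
\begin{proof}
Put $\theta=\Theta(X,x)$. Choose an affine representative on which $w$ is flat
with klt fibres, and let $\Theta_w(y)$ be the density at $y$ of the fibre
through $y$. By (V5) and Lemma~\ref{l:core}(b), we may assume that
$\Theta\ge\Theta_w\ge\theta$, and that every irreducible component of the closed
set $S=\{\Theta_w=\theta\}$ contains $x$.

Given $y\in S$, choose a smooth connected curve $\Gamma\to S$ through $x$ and
$y$. Pull back the family $w$ to $\Gamma$, with its tautological section, and
let $\fa_\lambda$ be given by (V5). Complete at a point of $\Gamma$ over $x$,
and lift $z_i|_{X_0}$ to $\zeta_i\in\fa_{d_i}$. By flatness, the $\zeta^\alpha$
with $\alpha\in\cS$ and $|\alpha|<\lambda$ form a basis of $R/\fa_\lambda$. So
$\zeta$ is compatible with the weighting of weight zero. Lemma~\ref{l:rigid}
gives $z_i\in\fa_{d_i}$ and $F^-=0$, first formally and then along all of
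$\Gamma$. Hence $z(y)=0$ and $F^-(w(y))=0$. Moreover, the minimizer $v$ of the
fibre at $y$ satisfies $v(z_i)\ge d_i$, and has the Hilbert function of $v_0$.

Let $G^y$ be the quotient of $\CC[z]$ by the parts of weight $e_j$ of the
$F_j(w(y),z)$. Let $\mathfrak b_\lambda\subset\fa_\lambda(v)$ be the ideal of
the fibre generated by the $z^\alpha$ with $|\alpha|\ge\lambda$. Then
$$\dim G^y_{<\lambda}\ge\dim\cO/\mathfrak b_\lambda\ge\dim\cO/\fa_\lambda(v)
=\dim G_{<\lambda}.$$
By generic flatness, the Hilbert function of $G^y$ is constant on the strata of
a finite stratification of $S$. By upper semicontinuity, it is therefore at most
that of $G^x=G$ for $y$ near $x$, in all degrees at once. So equality holds
throughout, which is (P2) at $y$. The spaces in (P3) now form vector bundles
over $S$, so (P3) holds near $x$. Thus we have a presentation at each nearby $y$
with $\Theta(X,y)=\theta$. By Lemmas~\ref{l:exist} and \ref{l:optimal},
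$\inv(X,y)\ge\inv(X,x)$, with equality only if $y\in Z$.

Conversely, $Z\subset X$, and admissibility and (T) persist along $Z$. It
remains to show that $\Theta\le\theta$ on $Z$. Since $b_i\le1$, the function
$c_{j\alpha}$ has order at least $e_j-|\alpha|$ at each $q\in Z$. Apply
Lemma~\ref{l:rees} to $X\times Z$, with weight $1$ on $w-w(q)$ and weight $0$ on
$q$. The divisor $\{s=0\}$ is then a flat $\mathbb Q$-Gorenstein family of klt
cones $C_q$ of dimension $n$, cut out by the initial forms of the $F_j$ at $q$
for the weights $(1,\dots,1;d)$. Being integral, $C_q$ is the spectrum of the
graded ring of the corresponding filtration of $\cO_{X,q}$. The Hilbert function
and the weight of a pluricanonical generator are constant in this family. By
\eqref{one} and (V2), we get a valuation at $q$ of log discrepancy $n$ and
volume $\theta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:res}}\label{s:end}
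Let $W$ be a singular model. Since $W/H$ is compact, Proposition~\ref{p:open}
shows that $\inv$ attains a minimum $(\theta,b)$, on a closed submanifold with
finitely many components. It also shows that all points of density $\theta$ have
normal forms with $(d,e)$ in some finite list $\mathcal L$. Choose $\phi$ as in
\eqref{phi}, for a set $\Sigma$ containing $b$ and all entries of $\mathcal L$.

Let $Z$ be a component of the minimum locus. Consider two such normal forms at a
point of $Z$. By Proposition~\ref{p:unique} and \eqref{phi}, a coordinate of
weight $\sigma$ in one has integer weight at least $\phi(\sigma)$ in the other.
So the integer weights define the same ideals. These ideals glue, and they are
invariant under $H\times\Aut_0(X)$. They form a weighted centre.

The $\CC^*$-action moves any point of $\{s=0\}\subset B$ arbitrarily close to
the origin of one of the charts of Lemma~\ref{l:rees}. Hence
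Lemma~\ref{l:blowup} applies, and $B^+$ is a model. Proposition~\ref{p:open},
applied to $B$ in these charts, shows that $\inv>(\theta,b)$ on
$B^+\cap\{s=0\}$. The rest of $B^+$ is $(W\setminus Z)\times\CC^*$. So the
minimum locus has lost one component, and after finitely many steps the minimum
increases.

Suppose that this process never ends. The densities which occur are those of
$n$-dimensional slices. By (V3), the minimal density is eventually a constant
$\theta<1$. By Lemma~\ref{l:rees} and Proposition~\ref{p:open}, one list
$\mathcal L$ serves for all later models. The $H$-orbits have codimension $n$
and $Z$ is invariant, so at most $n$ of the $b_i$ are non-zero. By (T), each of
them has the form
$$b_i=\Big(\delta-\sum_{p<i}\gamma_pb_p\Big)\Big/\gamma_i,$$
with $\delta$ in a fixed finite set. For given $b_1,\dots,b_{i-1}$, only
finitely many such numbers exceed any positive bound. So $b$ cannot increase
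infinitely often, a contradiction. We therefore reach a smooth model, and
Proposition~\ref{p:abelian} completes the proof. \hfill$\Box$

\section{Extremal metrics on the resolution: Proof of Theorem~\ref{thm:metric}}
We go up the sequence \eqref{tower} to obtain the metrics, and then down to
estimate them. All forms are pulled back to $Y$ and are $\TT$-invariant. We take
$dd^c=\frac{i}{2\pi}\partial\bar\partial$, and we write $\om_\vp=\om+dd^c\vp$
and $\Delta_\vp=\tr_\vp dd^c$.

\subsection{The Mabuchi energy under a plt blow-up}\label{s:energy}
Let $(X,\om)$ be one of the spaces in \eqref{tower}, with a K\"ahler form. Let
$\nu$ be the measure defined by a smooth metric on $K_X$, with Ricci form
$\rho$. As $X$ is klt, $\nu/\om_Y^n\in L^p$ for some $p>1$. Denote by $E$,
$E^\chi$ and $E_\ell$ the primitives, vanishing at $0$, of $\om_\vp^n$,
$n\chi\wedge\om_\vp^{n-1}$ and $\ell(m_\vp)\om_\vp^n$. Here $m_\vp$ is the
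moment map and $\ell$ is affine. With
$\Ent_\nu(\mu)=\int\log(\mu/\nu)\,\mu$, the relative Mabuchi energy is
$$M(\vp)=\Ent_\nu(\om_\vp^n)-E^\rho(\vp)+E_\ell(\vp),$$
for the unique $\ell$ which makes $M$ invariant under constants and $\TT^\CC$.
Let $\cE$ be the space of invariant finite energy potentials with $E=0$,
equipped with the distance $d_1$. Put
$d_\TT(\vp)=\inf_{g\in\TT^\CC}d_1(\vp,g\cdot0)$. Then $M$ is \emph{coercive} if
$M\ge\delta d_\TT-C$ on $\cE$ for some $\delta>0$.

We use the following facts from \cite{BBEGZ,PTT,BJT}. The functional $M$ is
lower semicontinuous and convex along geodesics. Sets of bounded entropy are
relatively compact in $\cE$, and it does not matter whether the entropy is taken
with respect to $\nu$ or $\om_Y^n$. Up to dimensional constants, $d_1(\vp,\psi)$
equals $\int|\vp-\psi|(\om_\vp^n+\om_\psi^n)$. On $d_1$-balls, the functionals
$E$, $E_\ell$, $E^\chi$ (for $\pm\chi\le C\om$) and $\int h\,\om_\vp^n$ (for $h$
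smooth on $X$) are H\"older continuous, with constants which do not depend on
the semipositive reference form. Finally, on $Y$, coercivity gives an extremal
metric, which minimizes $M$ \cite{CC,He}.

Let $X'\to X$ be a step of \eqref{tower}, with $K_{X'}=K_X+aD$. As $-D$ is
relatively ample, we can write
$$[D]=\beta-\eta+dd^c\sigma,\qquad\sigma\le0,$$
where $\beta$ and $\eta$ are K\"ahler forms on $X$ and $X'$. On $X'$ we use the
measure $\nu'=e^{-a\sigma}\nu$, whose Ricci form is $\rho-a\beta+a\eta$, and the
forms $\om_\eps=\om+\eps\eta$. For bounded $\vp$, integration by parts gives, up
to an additive constant which we drop,
\begin{gather}
M_\eps(\vp)=\Ent_\nu(\om_{\eps,\vp}^n)-E^\rho(\vp)+E_{\ell_\eps}(\vp)
+aE^{[D]}(\vp),\label{Meps}\\
E^{[D]}(\vp)=\int\sigma\,(\om_{\eps,\vp}^n-\om_\eps^n)+E^\beta(\vp)-E^\eta(\vp),
\label{ED}
\end{gather}
where the energies refer to $\om_\eps$. The functional $E^{[D]}$ is increasing.
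It is $O(\eps)$ on constants, because $D$ is exceptional. Evaluating
\eqref{Meps} on the smooth potentials $g\cdot0+c$, we see that
$\ell_\eps\to\ell$ and $M_\eps(0)\to M(0)$.

The next proposition adapts the argument of \cite[Theorem~A]{BJT} to a singular
$X'$.

\begin{prop}\label{p:step}
If $M$ is coercive, then so is $M_\eps$ for small $\eps>0$. Modulo $\TT^\CC$,
the minimizers of $M_\eps$ have entropy bounded independently of $\eps$, and
they subconverge in $L^1$ to minimizers of $M$ as $\eps\to0$.
\end{prop}
\begin{proof}
Let $\eps_j\downarrow0$, and let $\vp_j\in\cE(\om_{\eps_j})$ be such that
$d_1(\vp_j,0)$ and $M_{\eps_j}(\vp_j)$ are bounded above. We claim that the
measures $\mu_j=\om_{\eps_j,\vp_j}^n$ have bounded entropy, and that a
subsequence of $\vp_j$ converges in $L^1$ to some $\vp\in\cE(\om)$ with
\begin{equation}\label{claim}
M(\vp)\le\liminf M_{\eps_j}(\vp_j),\qquad
\limsup d_\TT(\vp_j)\le C_n\,d_\TT(\vp).
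\end{equation}
By truncating the densities of the $\mu_j$, we may assume that each $\vp_j$ is
bounded. The numbers $\sup\vp_j$ are bounded \cite[\S1.2]{BJT}. If $a\le0$, then
$aE^{[D]}(\vp_j)\ge-C\eps_j$, so \eqref{Meps} bounds $\Ent_\nu(\mu_j)$. If
$a>0$, then $E^\eta(\vp_j)\le C$, so \eqref{Meps} and \eqref{ED} bound
$\Ent_{\nu'}(\mu_j)$.

Pass to an $L^1$-limit $\vp$, and put $\vp^k=\max(\vp,-k)$. The
$\om_{\eps_j}$-psh functions $\vp_j^k=(\sup_{i\ge j}\max(\vp_i,-k))^*$ dominate
$\vp_j$ and decrease to $\vp^k$. By monotonicity and Bedford--Taylor
convergence,
\begin{equation}\label{usc}
E(\vp^k)\ge0,\qquad\limsup E^\eta(\vp_j)\le E^\eta(\vp^k).
\end{equation}
So $\vp$ has finite energy, and hence zero Lelong numbers on $Y$ \cite{BBEGZ}.
By the uniform Skoda theorem, $e^{-q\vp_j}$ is bounded in $L^1$ for every $q$.
The Legendre duality for entropy then gives
$\limsup_k\limsup_j\int|\vp_j-\vp^k|\mu_j\le C/q$, so this limit is zero. For
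$\mu_j^k=\om_{\eps_j,\vp^k}^n$, we have
$\int(\vp^k-\vp_j)(\mu_j-\mu_j^k)\ge0$, and therefore
$$\int|\vp_j-\vp^k|\,\mu_j^k\le\int|\vp_j-\vp^k|\,\mu_j
+2\int(\vp_j^k-\vp^k)\,\mu_j^k.$$
The last integral tends to $0$ with $j$. Hence
$\lim_k\limsup_jd_1(\vp_j,\vp^k)=0$.

The energies of the fixed function $\vp^k$ are polynomial in $\eps$. By H\"older
continuity, the values of $E$, $E^\rho$, $E^\beta$ and $E_{\ell_{\eps_j}}$ at
$\vp_j$ therefore converge to their values at $\vp$, and $\mu_j\to\mu=\om_\vp^n$
weakly on $X$. The second part of \eqref{claim} follows by comparison with
$\vp^k$. For $a\le0$, the first part follows from the lower semicontinuity of
$\Ent_\nu$. For $a>0$, note that $E^{[D]}(\vp^k)=0$ when $\eps=0$. Since
$\sigma\le0$ and $\om_{\vp^k}^n\ge{\bf1}_{\{\vp>-k\}}\mu$, \eqref{ED} and
\eqref{usc} give
$$\limsup E^\eta(\vp_j)\le\int\sigma\,(\mu-\om^n)+E^\beta(\vp).$$
Together with the lower semicontinuity of $\Ent_{\nu'}$, this proves the claim.

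Fix $R$ large. By \eqref{claim} and the coercivity of $M$, for small $\eps$ we
have $M_\eps(\vp)\ge M_\eps(0)+1$ whenever $d_1(\vp,0)=R$ and
$d_\TT(\vp)\ge R-1$. Convexity then gives $M_\eps\ge M_\eps(0)+d_\TT/R$ wherever
$d_\TT\ge R$. So $M_\eps$ is coercive, and the claim applies to translates of
its minimizers.

To see that their limits minimize $M$, take $\psi\in\cE(\om)$ with
$\om_\psi^n/\nu$ bounded, and solve $\om_{\eps,\psi_\eps}^n=c_\eps\om_\psi^n$.
The $\psi_\eps$ are uniformly bounded \cite{DP}, so $E^{[D]}(\psi_\eps)\to0$.
The argument above gives $\psi_\eps\to\psi$ and $M_\eps(\psi_\eps)\to M(\psi)$.
Thus $\limsup_{\eps\to0}\inf M_\eps\le\inf M$.
\end{proof}

\subsection{Uniform estimates}
Let $D_i,a_i,\eta_i,\sigma_i,\nu_i$ be the above data on $X_i$. We can take
$\eta_0=\om_X$ and $\beta_i=L\eta_{i-1}$, with $L$ large. Put
$\om_Y=L^{-N}\eta_N$ and $\psi=\sum L^{-i}\sigma_i$, so that
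$\om_X+dd^c\psi=\om_Y$ on $X^{\reg}$. We consider the K\"ahler forms
\begin{equation}\label{classes}
\om=\om_X+\eps_1\eta_1+\dots+\eps_N\eta_N,\qquad0<\eps_i\le1,
\end{equation}
and K\"ahler metrics $\om_\vp$ on $Y$, with $\sup\vp=0$ and density
$f=\om_\vp^n/\om_Y^n$. A bound on $\|f\|_{L^p}$, $p>1$, gives a bound on $|\vp|$
\cite{DP} and a lower bound on the Green function of $\om_\vp$ \cite{GT,GPSS}.
These bounds, and those of the next two lemmas, are independent of the $\eps_i$.

Both lemmas are variants of estimates of Chen--Cheng \cite{CC}. The auxiliary
equation in the first is chosen as in \cite{YL}. The barrier in the second is
used as in \cite{Sz,PT}.

\begin{lemma}\label{l:mean}
Let $u\colon Y\to[-\infty,\infty)$ be continuous. Suppose that, where it is
finite, $u$ is smooth and $\Delta_\vp u\ge-A-A\tr_\vp\om$. If
$\int(u_+-\vp)\,\om_\vp^n\le A$, then $\|e^u\|_{L^q(\om_Y^n)}\le C(A,q)$ for all
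$q<\infty$.
\end{lemma}
\begin{proof}
Choose a smooth $h$ with $1\le h-(u_+-\vp)\le2$. Solve
$\om_\chi^n=ch\,\om_\vp^n$ with $\sup\chi=0$; here $c\ge C^{-1}$. Let
$0<\delta<1$. At a maximum point of $u+\delta\chi-(A+1)\vp$ we have
$$0\ge-C+\delta\tr_\vp\om_\chi\ge-C+\delta n(ch)^{1/n}.$$
So $h\le C_\delta$ at this point, and hence $u\le C_\delta-\delta\chi$ on $Y$.
For small $\delta$, the integrals of $e^{-q\delta\chi}$ are uniformly bounded.
\end{proof}

\begin{lemma}\label{l:local}
Consider extremal metrics $\om_\vp$ for which $\ell$ and $\|f\|_{L^p}$ are
bounded. Then $|\log f|\le C(1-\psi)$, and these metrics are relatively compact
among K\"ahler metrics in $C^\infty_{\rm loc}(X^{\reg})$.
\end{lemma}
\begin{proof}
Put $F=\log f$, $\chi=\psi-\vp$ and $T=\tr_\vp\om_Y$. Then
$|\Delta_\vp F|\le C(1+T)$, and $\Delta_\vp\chi\ge T-n$ as distributions. Hence
$\Delta_\vp(\pm F+C\chi)\ge-C'$. Green's formula gives $\pm F+C\chi\le C''$,
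which is the first claim.

Let $\Delta$ be the Laplacian of $\om_Y$, and $\tau=\tr_{\om_Y}\om_\vp$. Given
$q\ge2$, put $Q=-qF+B\chi$ and $U=\tau e^{Q-F}$. For $B$ large we have
$Q\le C$, and the Aubin--Yau inequality gives
$$\Delta_\vp\log U\ge T-C+\tau^{-1}\Delta F.$$
Also $-\Delta F\le q^{-1}\Delta Q+C\tau$, since $\Delta\chi\ge-\tau$. We
integrate against $U^q\om_\vp^n$, which vanishes to high order on the
exceptional divisor:
$$\int U^q\big(q|\partial\log U|_\vp^2+T-C\big)\om_\vp^n
\le\frac1q\int U^{q-1}e^Q\Delta Q\,\om_Y^n
\le\frac{(q-1)^2}{4q}\int U^q|\partial\log U|_\vp^2\,\om_\vp^n.$$
In the last step we integrated by parts, completed the square, and used
$|\cdot|_{\om_Y}^2\le\tau|\cdot|_\vp^2$. Thus $\int U^q(T-C)\om_\vp^n\le0$.
Where $T\le C+1$, the function $U\le T^{n-1}e^Q$ is bounded. Hence
$\int U^q\om_\vp^n$ is bounded. So $\tau$ and $T\le\tau^{n-1}e^{-F}$ are bounded
in $L^q_{\rm loc}(X^{\reg})$ for every $q$.

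For cscK metrics, such bounds on a ball give interior bounds on the metric, its
inverse and all its derivatives \cite[Part~I, \S6]{CC}. For the extremal case
see \cite{PT}. The only new term is the gradient of the scalar curvature in the
Bochner formula for $|\partial F|^2_\vp$. This gradient is the extremal field,
whose squared norm is at most $C\tau$, so the term is absorbed.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:metric}}
The lower Ricci bound available on $X_i$ degenerates as
$\eps_1,\dots,\eps_{i-1}$ tend to zero. So we remove the parameters one at a
time. Put $\om^{(i)}=\om_X+\sum_{j\le i}\eps_j\eta_j$. We prove the following by
descending induction on $i$.

\smallskip
\noindent$(S_i)$ \emph{There is $p_i>1$ with the following property. Fix
$\eps_1,\dots,\eps_i$ such that the Mabuchi energy of $(X_i,\om^{(i)})$ is
coercive. Then there is a sequence of extremal metrics on $Y$, in the classes
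\eqref{classes} with $\eps_j\to0$ for $j>i$, whose densities are bounded in
$L^{p_i}$, whose affine functions $\ell$ converge to that of
$(X_i,\om^{(i)})$, and whose potentials converge in $L^1$ to a minimizer on
$X_i$.}
\smallskip

For $(S_N)$, take a constant sequence. Assume $(S_i)$, and fix
$\eps_1,\dots,\eps_{i-1}$ as in $(S_{i-1})$. Below, $C$ denotes constants which
do not depend on $\eps_i$. For small $\eps_i$, Proposition~\ref{p:step} and
$(S_i)$ give a sequence of extremal metrics $\hat\om_k=\om_k+dd^c\vp_k$, with
densities $f_k$. After applying one element of $\TT^\CC$ to the whole sequence,
we may assume that the limit has entropy at most $C$. By Lemma~\ref{l:local},
the $f_k$ converge almost everywhere. They are bounded in $L^{p_i}$, so their
entropies converge. Hence, for large $k$,
\begin{equation}\label{entropy}
\int f_k\log f_k\,\om_Y^n\le C,\qquad\int(-\vp_k)\,\hat\om_k^n\le C.
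\end{equation}

Put $\hat\nu=\nu_i$ if $a_i>0$, and $\hat\nu=\nu_{i-1}$ otherwise. In both cases
$\Ric\hat\nu\ge-C\om^{(i-1)}$ on $X^{\reg}$. The function
$F_k=\log(\hat\om_k^n/\hat\nu)$ differs by a smooth function from
$$-\min(a_i,0)\,\sigma_i-\sum_{j>i}a_j\sigma_j.$$
Its positive poles thus come from the divisor $P=\sum_{j>i}\max(a_j,0)D_j$,
pulled back to $Y$. This divisor is exceptional over $X_i$. So the mass
$\kappa_k$ of the measure $n[P]\wedge\hat\om_k^{n-1}$ tends to $0$.

Add a constant to the Green function of $\hat\om_k$ to make it non-negative.
This constant may depend on $\eps_i$, but not on $k$. Let $R_k\ge0$ be the
resulting Green potential of $n[P]\wedge\hat\om_k^{n-1}$. Then
\begin{equation}\label{small}
\int R_k\,\hat\om_k^n\to0\qquad(k\to\infty).
\end{equation}
The function $R_k+\sum_{j>i}\max(a_j,0)\sigma_j$ is smooth, and off $P$ the
Laplacian of $R_k$ is the constant $\kappa_k/\int\hat\om_k^n$. Hence
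$u_k=F_k-R_k$ has only negative poles, and
$$\Delta_{\vp_k}u_k\ge-C-C\tr_{\vp_k}\om_k.$$
Since $u_k\le F_k$, \eqref{entropy} and Lemma~\ref{l:mean} give
$\|e^{u_k}\|_{L^q}\le C_q$ for large $k$, with $C_q$ independent of $\eps_i$.

Choose $1<p<p'<p_i$ with $\hat\nu/\om_Y^n\in L^{p'}$. We have
$f_k=e^{R_k}e^{u_k}\hat\nu/\om_Y^n$, so H\"older's inequality gives
$\int_{\{R_k\le1\}}f_k^p\,\om_Y^n\le C$. By \eqref{small},
$\int_{\{R_k>1\}}f_k\,\om_Y^n\to0$. Interpolating with the $L^{p_i}$ bound, we
get $\int_{\{R_k>1\}}f_k^p\,\om_Y^n\to0$. Therefore
$$\limsup_{k\to\infty}\|f_k\|_{L^p}\le C,$$
independently of $\eps_i$. Now let $\eps_i\to0$. Proposition~\ref{p:step} and a
diagonal argument give $(S_{i-1})$, with $p_{i-1}=p$.

The theorem follows from $(S_0)$ and Lemma~\ref{l:local}, with
$\gamma=\frac12e^{C(\psi-1)}$. \hfill$\Box$

\section{K\"ahler--Einstein spaces and extremal orbifolds}
If the minimizers of $M$ on $\cE$ form a single $\TT^\CC$-orbit, then $M$ is
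coercive. This is the principle of Darvas--Rubinstein \cite{DR}, which needs
only the convexity, semicontinuity and compactness recalled in
\S\ref{s:energy}. In that case Theorem~\ref{thm:metric} applies, and any
minimizer can be made the limit by an automorphism.

\subsection{Proof of Corollary~\ref{cor:KE}}
The minimizers of the Mabuchi energy are the singular K\"ahler--Einstein
metrics \cite{BBGZ,BBEGZ}. If $\lambda\le0$, there is only one in the class, and
$\TT$ is trivial. If $\lambda>0$, then by \cite[\S5]{BBEGZ} we may assume that
$\TT$ preserves $\om_{KE}$, and the geodesic between two such metrics is
generated by $J\xi$ for a Killing field $\xi$. When both metrics are
$\TT$-invariant, $\xi$ commutes with $\TT$, and so lies in its Lie algebra by
maximality. Thus the minimizers form a single orbit. \hfill$\Box$

\subsection{Proof of Corollary~\ref{cor:orb}}
By Calabi's theorem we may assume that $\TT$ preserves $\om$. Regularizing its
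continuous local potentials gives a K\"ahler form $\om_X$ in the same class. We
take $\om$ itself as reference, so that
$$M=\int f\log f\,\om^n+Q,\qquad f=\om_\vp^n/\om^n,\qquad
Q=E_\ell-E^{\Ric\om}.$$
We must show that $\{M\le0\}=\TT^\CC\cdot0$. For cscK manifolds this is due to
\cite{BDL}; we give a direct argument which applies to orbifolds. The set
$\{M\le0\}$ is connected by convexity, and the orbit is closed. So if they
differ, there are $\vp_j\to0$ outside the orbit with $M(\vp_j)\le0$. After small
translations by $\TT^\CC$ and constants, we may assume that the $\vp_j$ are
$L^2$-orthogonal to the constants and to the Killing potentials of $\TT$.

Put $I(\vp,\psi)=\int(\psi-\vp)(\om_\vp^n-\om_\psi^n)$. If $\psi$ is smooth in
the orbifold sense and $\om_\psi\ge\om/2$, then differentiating twice along the
segment from $\psi$ to $\vp$ gives
\begin{equation}\label{taylor}
|Q(\vp)-Q(\psi)-dQ_\psi(\vp-\psi)|+\|d(\vp-\psi)\|_{L^2}^2\le CI(\vp,\psi).
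\end{equation}
Let $t_j^2=I(\vp_j,0)$. Since $dQ_0=0$, we have $\int f_j\log f_j\le Ct_j^2$.
As $(\sqrt f-1)^2\le f\log f-f+1$, the functions $h_j=2(\sqrt{f_j}-1)/t_j$ are
bounded in $L^2$. The functions $u_j=\vp_j/t_j$ are bounded in $W^{1,2}$. We may
assume that $h_j\to h$ weakly and $u_j\to u$ strongly in $L^2$. Note that
$(f_j-1)/t_j=h_j+t_jh_j^2/4$.

For $0<\delta<1$, comparing $f$ with $e^{|\vp|/\delta}$ gives
$$|\vp|(\sqrt f-1)^2\le C\delta(f\log f-f+1)
+{\bf1}_{\{|\vp|>\delta\}}e^{2|\vp|/\delta}.$$
By the Sobolev inequality, $\{|\vp_j|>\delta\}$ has volume $O(t_j^q)$ for some
$q>2$. By the uniform Skoda theorem, $e^{2|\vp_j|/\delta}$ is bounded in every
$L^r$. Hence $\int|\vp_j|h_j^2\to0$. It follows that, for smooth invariant
$\chi$,
$$t_j^{-2}I(\vp_j,t_j\chi)\to\int(\chi-u)(h-\Delta\chi).$$
The case $\chi=0$ shows that $u\ne0$. Now let $\chi\to\Delta^{-1}h$ in
$W^{2,2}$. Then \eqref{taylor} shows that $\Delta u=h$, and that
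$t_j^{-2}Q(\vp_j)\to\frac12Q''_0(u,u)$. Moreover, the inequality
$\int f\log f\ge\int(t\chi f-e^{t\chi}+1)$ gives
$\liminf t_j^{-2}\int f_j\log f_j\ge\frac12\int h^2$. Therefore
$$\int(\Delta u)^2+Q_0''(u,u)\le0.$$
The left-hand side is the Hessian of $M$ at $\om$, which is a positive multiple
of $\int|\bar\partial\nabla^{1,0}u|^2$. So $u$ is an invariant Killing
potential. By maximality it is a Killing potential of $\TT$, and orthogonality
gives $u=0$, a contradiction. \hfill$\Box$

\end{document}
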